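\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\tC}{\widetilde C}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}\newcommand{\cY}{\mathcal Y}
\newcommand{\G}{\mathbf G}\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\im}{im}

\title{Finiteness of constant cycle curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A curve in a K3 surface $S$ is a constant cycle curve if all of its points are rationally equivalent in $S$. Huybrechts proved that a linear system contains finitely many such curves of each order. We prove a theorem of Manin--Mumford type which treats all orders together. On any complex projective K3 surface, all but finitely many constant cycle curves in a linear system have a Jacobian that is related to the transcendental lattice by a condition of Kuga--Satake type. We deduce that a very general polarised K3 surface of any degree has finitely many constant cycle curves in its primitive linear system. Over $\Qb$ we also prove that the constant cycle curves in a linear system have bounded height.
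\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a complex projective K3 surface. An integral curve $C\subset S$ is a \emph{constant cycle curve} if all of its points have the same class in $\CH_0(S)$. This paper is concerned with the number of such curves in a linear system $|L|$.

Constant cycle curves were introduced by Huybrechts \cite{Huy} and Voisin \cite{Voi} as a generalisation of rational curves. Like rational curves they are rigid, so $|L|$ contains at most countably many. Each has an \emph{order}, which is the order of a torsion class in the Chow group of $S$ over $\C(C)$. Huybrechts proved that $|L|$ contains finitely many of bounded order \cite[Proposition 5.1]{Huy}. The bound cannot always be dropped: on the Kummer surface of $E_1\times E_2$ the images of the curves $E_1\times\{t\}$, for $t$ torsion, are infinitely many constant cycle curves in one pencil \cite{Huy,Hua}. This leaves the problem of deciding when finiteness holds with no bound on the order. To our knowledge it was open even for the plane sections of a very general quartic.

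In the Kummer example the cohomology of the curves is visibly related to that of the surface. We show that a relation of this kind is the only way in which finiteness can fail. Let $T\subset H^2(S,\Z(1))$ be the transcendental lattice, let $\tC$ be the normalisation of $C$, and put
\[
V_C=H^1(\tC,\Z(1)),\qquad H_C=T\otimes V_C.
\]
The Hodge structure $H_C$ has weight $-1$ and types $(1,-2)$, $(0,-1)$, $(-1,0)$, $(-2,1)$. A Hodge substructure has \emph{level one} if only the two middle types occur.

\begin{definition}
An integral curve $C\subset S$ is \emph{special} if $H_C\otimes\Q$ contains a non-zero Hodge substructure of level one.
\end{definition}

\begin{theorem}\label{main}
Let $S$ be any complex projective K3 surface. In each linear system on $S$, all but finitely many constant cycle curves are special.
\end{theorem}

Special curves usually have large genus. By Zarhin \cite{Zar}, the algebra $E$ of Hodge endomorphisms of $T_\Q$ is a totally real or CM field.

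\begin{corollary}\label{genus}
Suppose that $E$ is totally real, and put $m=\dim_ET_\Q$. Then each linear system on $S$ contains finitely many constant cycle curves of geometric genus less than
\[
[E:\Q]\cdot2^{\lfloor(m-3)/2\rfloor}.
\]
\end{corollary}

For a very general polarised K3 surface the bound is $512$. For any K3 surface of Picard number one it is $512$, $12$ or $7$. In particular, every quartic of Picard number one, including those defined over $\Qb$, has finitely many plane sections that are constant cycle curves. In the Kummer example with $E_1,E_2$ very general the bound is $1$, so there it is sharp. In the primitive class no restriction on the genus is needed.

\begin{theorem}\label{primitive}
Let $(S,L)$ be a very general primitively polarised K3 surface of any degree. Then $|L|$ contains finitely many constant cycle curves.
\end{theorem}

We do not determine whether a very general K3 surface can have infinitely many special constant cycle curves in $|kL|$ for some $k\ge2$. Such curves would have genus at least $512$.

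The proofs use an Abel--Jacobi invariant $\nu(C)$ in the intermediate Jacobian of $H_C$, which is torsion for a constant cycle curve. Its derivative, contracted with the symplectic form, is the map that sends a normal vector field along $C$ to a holomorphic differential on $\tC$. Hence the real coordinates of $\nu$ immerse every family of curves in a vector space, and constant cycle curves become rational points of the image. We count these points by the method of Pila and Zannier \cite{PZ}. The main case is that of a surface over $\Qb$, where we need a polynomial lower bound for Galois orbits, Proposition~\ref{orbits}. It rests on the following result, which has no exceptional curves.

\begin{theorem}\label{height}
Let $S$ be a K3 surface over $\Qb$. The constant cycle curves in a linear system form a set of bounded Weil height in $|L|(\Qb)$.
\end{theorem}

Normal functions were already used in \cite{Huy}. For normal functions with values in abelian varieties, the analogue of Theorem~\ref{main} is the relative Manin--Mumford problem, studied by Masser and Zannier \cite{MZ} and settled by Gao and Habegger \cite{GH}. For non-algebraic intermediate Jacobians, the positive-dimensional part of a torsion locus was studied by Kerr and Tayou \cite{KT} and Gao and Zhang \cite{GZ,GZ2}, and our use of the Ax--Schanuel theorem is modelled on theirs. Gao and Zhang also proved a height inequality for Ceresa cycles, which gives finiteness for torsion points of bounded degree in an open set. Theorem~\ref{main} controls isolated torsion points of all degrees.

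In Section~\ref{sec:nf} we define $\nu$ and prove the functional transcendence statement that we need. Section~\ref{sec:ht} proves Theorem~\ref{height}, and Section~\ref{sec:gal} bounds Galois orbits. The finiteness statements are proved in Section~\ref{sec:fin}. Appendix~\ref{app} contains the estimate for local heights at places of bad reduction.

\section{The normal function of a family of curves}\label{sec:nf}

In this section we attach a point of an intermediate Jacobian to each integral curve in $S$ and study its variation. Throughout, $\sigma$ is a holomorphic symplectic form on $S$, and $f:\tC\to S$ is induced by normalisation.

\subsection{The Abel--Jacobi invariant}
Choose a point $o$ on a rational curve in $S$, and a basis $D_i$ of $\Pic(S)$ with dual basis $D_i^\vee$ of $\Pic(S)_\Q$. Let $m_0>0$ clear the denominators of the $D_i^\vee$, and put
\[
\Pi=m_0\Big(\Delta_S-o\times S-S\times o-\sum_iD_i\times D_i^\vee\Big)\in\CH^2(S\times S).
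\]
Its cohomology class lies in $T_\Q\otimes T_\Q$ and is $m_0$ times the projector onto $T_\Q$. Define
\begin{equation}\label{kappa}
\kappa_C=(1\times f)^*\Pi=m_0\Big(\Gamma_f-o\times\tC-\sum_iD_i\times f^*D_i^\vee\Big)\in\CH^2(S\times\tC),
\end{equation}
where $\Gamma_f$ is the graph of $f$. This class is homologically trivial, since $f^*T=0$. As a correspondence it sends $\Pic(S)$ to zero in $\Pic(\tC)$. Hence its Abel--Jacobi invariant is a point
\[
\nu(C)\in J(H_C)=H_{C,\C}/(F^0+H_C)\cong H_{C,\R}/H_C.
\]

\begin{lemma}\label{torsion}
If $C$ is a constant cycle curve, then $\kappa_C$ is torsion.
\end{lemma}
\begin{proof}
The points of $C$ are rationally equivalent to $o$ \cite{Voi}. By the Bloch--Srinivas argument \cite[Proposition 3.7]{Huy}, a multiple of $\Gamma_f-o\times\tC$ is supported over finitely many points of $\tC$. So with rational coefficients $\kappa_C=\sum D_i\times\mathfrak d_i$ for divisor classes $\mathfrak d_i$ on $\tC$. Applying both sides to $D_j^\vee$ gives $\mathfrak d_j=0$.
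\end{proof}

If $S$ is defined over a subfield $k\subset\C$, then constant cycle curves are defined over $\bar k$ and are permuted by $G_k=\mathrm{Gal}(\bar k/k)$ \cite[Proposition 3.6]{Huy}. We take $k$ finitely generated, and large enough that $o$ and the $D_i$ are defined over it. After a further finite extension, the integral members of $|L|$ are partitioned into finitely many smooth, geometrically irreducible, locally closed $k$-subvarieties $Y\subset|L|$ over which the normalisations form a smooth family $\cC\to Y$. We call these \emph{strata}. It suffices to prove our results on each stratum. The $H_C$ form a polarisable variation of Hodge structure $H$ on $Y$, and $\nu$ is an admissible normal function.

\subsection{Betti coordinates}
On a simply connected open subset of $Y$, trivialise the local system $H$. Lift $\nu$ to a holomorphic map $\tilde\nu$ with values in $H_\C$, and to a real analytic map $\beta$ with values in $H_\R$, so that
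\begin{equation}\label{betti}
\tilde\nu(y)-\beta(y)\in F^0_y.
\end{equation}
The map $\beta$ is the \emph{Betti map}, and $\nu(y)$ is torsion exactly when $\beta(y)$ is rational.

A tangent vector $v\in T_yY$ is a normal vector field along $C_y$, and defines the holomorphic differential $\phi(v)=(\iota_vf^*\sigma)|_{\tC_y}$. It is non-zero for $v\ne0$, since $\sigma$ is non-degenerate. For smooth curves, a primitive of $\phi$ embeds the deformation space locally into $H^1(C,\C)$; see \cite{KS} and \cite[Section 2.1]{CNST}. The next lemma identifies such a primitive with a component of $\beta$.

\begin{lemma}\label{immersion}
The contraction of $d\beta(v)\in T_\R\otimes V_\R$ with $\sigma$ is a fixed non-zero multiple of $[\phi(v)]$. Hence $d\beta$ is injective. Its image lies in $H^{-1,0}\oplus H^{0,-1}$.
\end{lemma}
\begin{proof}
Trivialise $\cC$ smoothly over a path $y(t)$ with initial velocity $v$, and fix a closed $1$-form $\eta$ on the fibre. For every $t$ the closed form $\sigma\wedge\eta$ lies in $F^2$ of the de Rham complex of $S\times\tC_{y(t)}$. So, up to a constant, its pairing with $\beta(y(t))$ is its integral over a $3$-chain bounding the cycle \eqref{kappa}. The chains for $t$ and $0$ may be taken to differ by the chain swept out by this cycle. Only $\Gamma_f$ contributes, because $\sigma$ vanishes on $o$ and on the $D_i$. The derivative at $t=0$ is therefore $\pm m_0\int_{\tC}\phi(v)\wedge\eta$, which proves the first two claims. By Griffiths transversality and \eqref{betti}, $d\beta(v)\in F^{-1}$. As $d\beta(v)$ is real, the last claim follows.
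\end{proof}

Below, \emph{definable} refers to the o-minimal structure $\R_{\mathrm{an},\exp}$, which has analytic cell decomposition \cite{DM}. We use the definability of mixed period maps \cite{BBKT} in the following form. The base of an admissible normal function is covered by finitely many definable open sets, which we call \emph{charts}, on each of which $H$ is trivialised and a branch of $\beta$ is definable and bounded.

\subsection{Functional transcendence}
We consider two settings.
\begin{enumerate}
\item[(a)] The surface $S$ is fixed, and $\cY=Y$ is a stratum.
\item[(b)] The surface varies over a smooth curve $B$ with non-constant period map. The data $o$, $D_i$ and a stratum extend over $B$, giving a smooth family $\cY\to B$ of subvarieties of the linear systems. Here $T$ is the local system orthogonal to the $D_i$.
\end{enumerate}
In both settings $\nu$ is an admissible normal function on $\cY$. In setting (b), Lemma~\ref{immersion} applies to the fibres of $\cY\to B$.

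A rational subspace $M\subset H_\Q$ is a Hodge substructure of level one at $y$ if and only if
\begin{equation}\label{closed}
M_\C\subset F^{-1}_y,\qquad\dim(M_\C\cap F^0_y)\ge\tfrac12\dim M.
\end{equation}
These are closed analytic conditions on $y$.

\begin{proposition}\label{AS}
Let $c:\Delta\to\cY$ be a non-constant holomorphic disc, and let $\gamma:\Delta\to H_\C$ be holomorphic with $\tilde\nu(c(t))-\gamma(t)\in F^0_{c(t)}$. In setting \textup{(a)}, assume that $\gamma(\Delta)$ lies in an algebraic curve. In setting \textup{(b)}, assume that $\gamma$ is a constant in $H_\R\setminus H_\Q$. Then some non-zero rational subspace of $H_\Q$ satisfies \eqref{closed} at every point $c(t)$.
\end{proposition}
\begin{proof}
View $\nu$ as an extension $0\to H\to\cE\to\Z\to0$ of variations of mixed Hodge structure. Let $Y'$ be a connected finite \'etale cover of a smooth dense open subset of the Zariski closure of $c(\Delta)$, on which the algebraic monodromy group $P$ of $\cE$ is connected. Since \eqref{closed} is analytic, we may pass to a smaller disc and lift it to $Y'$.

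The image of $P$ in $GL(H_\Q)$ is semisimple. The kernel is a vector subgroup $M\subset H_\Q$. It is normal in the generic Mumford--Tate group \cite{And}, so it is a subvariation of $H_\Q$. The monodromy of $\cE_\Q/M$ is reductive, so its invariants surject onto $\Q$. These invariants form a constant mixed Hodge structure, by the theorem of the fixed part \cite{SZ}. Therefore
\begin{equation}\label{fixed}
\beta\bmod M_\R\ \text{ is locally constant and lies in }(H_\Q/M)^P_\R+H_\Q/M.
\end{equation}
Put $\delta=1$ in setting (a), $\delta=0$ in setting (b), and $d=\dim Y'+\delta-1$. In setting (b) the disc is not contained in a fibre, by Lemma~\ref{immersion}, so $d$ is the dimension of a general fibre of $Y'\to B$. In both settings, \eqref{fixed} and Lemma~\ref{immersion} give
\begin{equation}\label{upper}
d\le h^{-1,0}(M).
\end{equation}

Let $\check D$ and $\check D_0$ be the $P(\C)$-orbits of the Hodge filtrations of $\cE$ and $H$. The fibres of $\check D\to\check D_0$ contain the orbits of $M_\C$, which have dimension $\dim M_\C/F^0$. The mixed Ax--Schanuel theorem \cite{Chi,GK} implies that the graph of the period map over a Zariski dense disc in $Y'$ has Zariski closure of dimension at least $\dim\check D+1$ in $Y'\times\check D$. Along our disc, the filtration on $\cE$ is determined algebraically by the filtration on $H$ and by $\gamma(t)$. So this closure has dimension at most $\dim Y'+\dim\check D_0+\delta$. It follows that
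\[
d\ge\dim M_\C/F^0=h^{-1,0}(M)+h^{-2,1}(M).
\]
Comparison with \eqref{upper} gives
\begin{equation}\label{equal}
h^{-2,1}(M)=0,\qquad d=h^{-1,0}(M).
\end{equation}
This proves the proposition if $M\ne0$, and in setting (a) we have $M\neq0$ because $d\ge1$.

Suppose that $M=0$ in setting (b). As $\gamma$ is not rational, \eqref{fixed} shows that the constant Hodge structure $H_\Q^P$ is non-zero. A non-zero element of type $(-2,1)$ in it would be a flat map $T_\C\to V_\C$ with kernel $\bar\sigma^\perp$. The period map would then be constant. Hence $H_\Q^P$ has level one, and it is the required subspace.
\end{proof}

\section{Heights of constant cycle curves}\label{sec:ht}

In this section $k$ is a number field. We prove Theorem~\ref{height} by comparing, place by place, the Beilinson--Bloch height of $\kappa_C$ with the Weil height of $C$. By Noetherian induction it suffices to work on a dense open subset of a stratum $Y$.

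\subsection{Local height pairings}
Let $Z,W$ be disjoint homologically trivial $1$-cycles on $X=S\times\tC$ over a number field $K$. Beilinson \cite{Bei} defines local pairings $\langle Z,W\rangle_w$; see also \cite{Scl}. At an archimedean place the pairing is $\frac12\int_Wg$, where $g$ is a Green form with $dd^cg+\delta_Z=0$. At a finite place it is defined $\ell$-adically, as recalled in Appendix~\ref{app}. We use two standard properties.
\begin{enumerate}
\item[(H1)] If $Z$ is torsion in $\CH^2(X)$, then there is $u\in K^\times\otimes\Q$ with $\langle Z,W\rangle_w=-\log|u|_w$ for all $w$.
\item[(H2)] Over a discrete valuation ring, suppose that $Z$ and $W$ extend to a regular projective model, with cohomology classes that vanish on the geometric closed fibre. Then the pairing is the intersection number of the extensions, multiplied by $-\log|\varpi|$ for a uniformiser $\varpi$.
\end{enumerate}

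By the moving lemma, choose representatives $\Pi_1,\Pi_2$ of $\Pi$ that meet each other properly, and that meet $S\times C_y$ properly in disjoint sets for one $y\in Y$. After enlarging $k$ and shrinking $Y$, this holds for all $y$. Then
\[
Z_y=(1\times f_y)^*\Pi_1,\qquad W_y=(1\times f_y)^*\Pi_2
\]
are disjoint representatives of $\kappa_{C_y}$. The zero-cycle
\[
\xi=\mathrm{pr}_{2*}(\Pi_1\cdot\Pi_2)=\sum_jn_jp_j
\]
on $S$ has degree $m_0^2\operatorname{rank}T>0$. Let $\Xi=\sum n_j\{C\mid p_j\in C\}$, a divisor on $|L|$ which is disjoint from $Y$. Fix an adelic metric on $L$ and adelic norms on $H^0(S,L)$. If $s_y$ is an equation of $C_y$, then
\[
\lambda_w(y)=-\sum_jn_j\log\frac{\|s_y(p_j)\|_w}{\|s_y\|_w}
\]
are local Weil functions for $\Xi$.

\begin{proposition}\label{local}
There are constants $c_v$, indexed by the places of $k$ and almost all zero, with the following property. For every constant cycle curve $y\in Y(\Qb)$ and every place $w$ of $k(y)$ above $v$,
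\[
|\langle Z_y,W_y\rangle_w-\lambda_w(y)|\le c_v.
\]
\end{proposition}

Theorem~\ref{height} follows by summing over $w$ with the usual weights. The pairings sum to zero by Lemma~\ref{torsion}, (H1) and the product formula. The $\lambda_w(y)$ sum to $\deg\xi\cdot h(y)+O(1)$.

We now prove Proposition~\ref{local} at almost all finite places and at the archimedean places. The remaining places are treated in Appendix~\ref{app}.

\subsection{Places of good reduction}\label{good}
Spread out $S$, $L$, the $D_i$, the $\Pi_i$ and $\xi$ over an open subset of $\operatorname{Spec}\mathcal O_k$, with $\cS$ a smooth model of $S$. The relative Hilbert scheme of integral curves of degree at most $\deg L$, with respect to a fixed polarisation, is of finite type. Shrink the base so that it is flat. Then every component of a member of $|L|$ on a geometric closed fibre lifts to characteristic zero, so its class is orthogonal to $T$.

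For $w$ above a remaining place, choose a regular model $\cC_w$ of $\tC_y$ with a morphism to $\cS$. Pull back the extensions of $\Pi_1$ and $\Pi_2$ to the regular scheme $\cS\times\cC_w$. Their classes vanish on the geometric closed fibre, because $T$ pulls back to zero on each component of the closed fibre of $\cC_w$. By (H2) and the projection formula, $\langle Z_y,W_y\rangle_w$ is the local intersection number of the closures of $\xi$ and $C_y$ in $\cS$. This equals $\lambda_w(y)$ outside a finite set of places of $k$ that does not depend on $y$.

\subsection{Archimedean places}\label{arch}
Fix a K\"ahler metric on $S$. Let $e_a$ be harmonic forms giving a basis of the real $(1,1)$-classes in $T_\R$, and let $e^a$ be the dual basis. The harmonic representative $\omega$ of $[\Pi]$ pulls back to $m_0\sum e_a\wedge f^*e^a$ on $X=S\times\tC_y$. Since $\int_{\tC_y}f^*e^a=0$, there are functions $\psi_a$ on $\tC_y$ with $dd^c\psi_a=f^*e^a$. Put $\eta=m_0\sum\psi_ae_a$, so that $dd^c\eta=\omega$ on $X$.

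Fix Green forms $g_i$ for $\Pi_i$ with $dd^cg_i+\delta_{\Pi_i}=\omega$. On $X$ the form $g_1-\eta$ computes the local pairing. Hence the star product \cite{GS} satisfies
\begin{equation}\label{star}
\int_Xg_1*g_2=\int_{W_y}g_1+\int_Xdd^c\eta\wedge g_2=2\langle Z_y,W_y\rangle_w+\int_X\eta\wedge\omega.
\end{equation}
By functoriality of the star product, the left side is the integral over $C_y$ of a fixed Green form for $\xi$, representing $\mathrm{pr}_{2*}(g_1*g_2)$. Commutativity of its star product with $-\log\|s_y\|^2$ shows that this integral is $2\lambda_w(y)+O(1)$.

The last term in \eqref{star} is a fixed linear combination of the integrals $\int\psi_a\,dd^c\psi_b$. So it remains to bound $\|d\psi_a\|_{L^2}$ independently of $y$. Let $C_0$ be any member of $|L|$, and let $U$ be a neighbourhood that deformation retracts onto its support. The form $e^a$ has integral zero on each component of $C_0$, so $e^a=d\theta$ on $U$. For $C_y$ contained in a fixed neighbourhood $U'\Subset U$ of $C_0$, Stokes' theorem gives
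\[
\|d\psi_a\|_{L^2}^2\ll\Big|\int_{\tC_y}d\psi_a\wedge f^*\theta\Big|\ll\|d\psi_a\|_{L^2}\cdot\sup_{U'}|\theta|\cdot\operatorname{area}(C_y)^{1/2}.
\]
The area is constant and $|L|$ is compact, so the bound is uniform.

\section{Galois orbits}\label{sec:gal}

In this section $k$ is again a number field, and we prove the following bound. The letter $c$ denotes positive constants that depend only on $S/k$ and on the stratum, or on the dimension $g$ below. Its value may change from line to line.

\begin{proposition}\label{orbits}
Let $y\in Y(\Qb)$ be a constant cycle curve, and let $n$ be the order of $\nu(y)$. Then $\nu$ has order $n$ at every $G_k$-conjugate of $y$, and $n\le c\,[k(y):k]^c$.
\end{proposition}

Bloch's map from the torsion of $\CH^2(X_{\Qb})$ to $H^3(X_{\Qb},\Q/\Z(2))$ is Galois equivariant, and agrees with the Abel--Jacobi map on homologically trivial classes \cite{Blo}. This gives the first assertion. It also shows that $\nu(y)\in T\otimes V_{C_y}\otimes\Q/\Z$ is fixed by $G_{k(y)}$. Using the intersection form, we obtain an equivariant homomorphism from $T\otimes\widehat\Z$ to the torsion of the Jacobian of $\tC_y$, of order at least $n/c$. By Theorem~\ref{height} these Jacobians have bounded Faltings height. So it suffices to prove the next statement, which exploits the difference between the weights of $T$ and $V_C$.

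\begin{proposition}\label{weights}
Let $J$ be a principally polarised abelian variety of dimension $g$ over a finite extension $K$ of $k$. Put $R=\max(2,[K:\Q],h_{\mathrm{Fal}}(J))$. If there is a $G_K$-equivariant homomorphism $\vartheta:T/nT\to J[n]$ of order $n$, then $n\le cR^c$.
\end{proposition}

After an extension of bounded degree, all endomorphisms of $J$ are defined over $K$. Replacing $T$ by a commensurable lattice, we assume that it is an $\mathcal O_E$-module. We use three known results, enlarging $k$ if necessary.
\begin{itemize}
\item The Mumford--Tate group $\G$ of $T$ is the special orthogonal or unitary group of $T_\Q$ over $E$ \cite{Zar}. In the first case $\dim_ET_\Q\ge3$ \cite{vG}. In particular $\G$ spans $\End_E(T_\Q)$. The image of $G_k$ is an open subgroup of $\G(\mathbb A_f)$ \cite{CM}.
\item The discriminant of $\End(J)$ is at most $cR^c$. An abelian variety that is $K$-isogenous to $J$ is linked to it, in both directions, by $K$-isogenies of degree at most $cR^c$ \cite{MW1,MW2,GR}.
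\item The motive $T$ lies in the category of absolute Hodge motives generated by abelian varieties \cite{DMOS}. On a motive of this category which has rank one over a coefficient field, the Galois group acts through an algebraic Hecke character, with infinity type given by the Hodge types \cite[Chapter I]{Sch}.
\end{itemize}

\subsection{Two lemmas}

\begin{lemma}\label{span}
For any prime $\ell$ and any open subgroup $\Gamma\subset\G(\Z_\ell)$ of index $I$, the $\Z_\ell$-span of $\Gamma$ has index at most $cI^c$ in $\End_{\mathcal O_E}(T)\otimes\Z_\ell$.
\end{lemma}
\begin{proof}
Let $s$ be the rank of $\End_{\mathcal O_E}(T)$. Let $P(g_1,\dots,g_s)$ be the determinant of $s$ elements of $\G$ with respect to a basis of this lattice. It is a non-zero regular function on $\G^s$. We claim that $|P|_\ell\le\epsilon$ on a proportion at most $c\epsilon^{1/c}$ of $\G(\Z_\ell)^s$, uniformly in $\ell$.

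Cover a smooth model of $\G^s$ over some $\Z[1/N]$ by finitely many affine open sets that are \'etale over affine space. On each of them $P$ is algebraic over the coordinates, so it divides a non-zero polynomial $Q$ in the coordinates. After a linear substitution and an increase of $N$, we may assume that $Q$ is monic in one variable. If $|Q|_\ell\le\epsilon\le1$, then that variable is within $\epsilon^{1/\deg Q}$ of a root. This gives the estimate on affine space. For $\ell\nmid N$ the coordinate maps have fibres of bounded size and locally preserve the canonical measure. The total mass of $\G(\Z_\ell)^s$ is bounded below, so the claim follows for these $\ell$. For each $\ell\mid N$, apply the same argument to a finite cover of $\G(\Z_\ell)^s$ by coordinate balls.

The subgroup $\Gamma^s$ has proportion $I^{-s}$, so it contains a point with $|P|_\ell^{-1}\le cI^c$.
\end{proof}

The second lemma adapts the class field theory argument used for torsion points of CM abelian varieties \cite{Sil}. Let $(E_0,V_0)=(E,T_\Q)$. For $j\geq1$, let $V_j$ run through the isotypic components of $H_1(J,\Q)$, and let $E_j$ be the centre of the corresponding factor of $\End(J)_\Q$.

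\begin{lemma}\label{hecke}
There are integers $w_j$, with $w_0=0$ and $0<|w_j|\le c$ for $j\geq1$, and a subgroup $\mathcal A\subset\widehat\Z^\times$ of index at most $[K:\Q]$, with the following property. For each $a\in\mathcal A$ there is $\tau\in G_K$ such that
\[
\det\nolimits_{E_j}(\tau\mid V_j\otimes\mathbb A_f)=a^{w_j}\quad\text{for all }j.
\]
\end{lemma}
\begin{proof}
The determinant on $V_j$ comes from a Hecke character $\chi_j:\mathbb A_K^\times\to E_j^\times$. Its weight is zero for $j=0$ and non-zero otherwise. The infinity types assign a vector of bounded integers, of bounded length, to each embedding of $K$. The partition of the embeddings by these vectors is Galois invariant. So there is a subfield $K_0\subset K$ of bounded degree such that $\chi_j=r_j\circ N_{K/K_0}$ on $K^\times$, with $r_j$ a homomorphism of algebraic tori. On $\mathbb G_m$ the map $r_j$ is a bounded power, which is trivial exactly when $j=0$.

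Let $\mathcal A$ consist of those $a$ which, as ideles of $K_0$, have the form $a=b\,N_{K/K_0}(s)$ with $b\in K_0^\times$ and $s\in\mathbb A_K^\times$. By class field theory its index is at most $[K:K_0]$. The suitably normalised Artin symbol of $s$ has determinant
\[
\chi_j(s)\,r_j(N_{K/K_0}s)_f^{-1}=\zeta_j\,r_j(a)^{-1},\qquad\zeta_j=\chi_j(s)r_j(b)\in E_j^\times.
\]
This formula shows that $\zeta_j$ is a unit. At each embedding of $E_j$, the number $\zeta_j$ is the value at $s$ of the associated complex idele class character. It has modulus one, because $s$ has idele norm one. Hence $\zeta_j$ is a root of unity, of bounded order. Take $\tau$ to lift a fixed bounded power of the Artin symbol.
\end{proof}

\subsection{Proof of Proposition~\ref{weights}}
We show that, modulo most of $n$, a summand of $T$ is isomorphic to a summand of the Tate module of $J$. We then compare determinants. Let $\omega(n)$ be the number of primes dividing $n$. Call a family $(b_\ell)_{\ell\mid n}$ of powers of the primes $\ell$ \emph{small} if $\prod b_\ell\le c^{\omega(n)+1}R^c$.

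Replace $J$ by an isogenous variety whose endomorphism ring $\mathcal O$ is a maximal order. This divides $n$ by at most $cR^c$, and the isogeny estimate remains valid. Write $T\otimes\Z_\ell=\bigoplus_{\mathfrak l\mid\ell}T_{\mathfrak l}$. For each $\ell^m\parallel n$, choose $\mathfrak l$ such that $\vartheta|_{T_{\mathfrak l}}$ has order $\ell^m$. Let $\Lambda\subset J[n]$ be the sum of the images of the chosen $T_{\mathfrak l}$. It is Galois stable. Composing $J\to J/\Lambda$ with an isogeny of degree at most $cR^c$ back to $J$ gives an isogeny $\varepsilon\in\mathcal O$ with
\[
\Lambda\subset\ker\varepsilon,\qquad[\ker\varepsilon:\Lambda]\le cR^c.
\]

The ring $\mathcal O\otimes\Z_\ell$ is a product of matrix rings $\mathrm{Mat}_{p_\lambda}(\mathcal D_\lambda)$. Here $\mathcal D_\lambda$ is the maximal order of a division algebra, with uniformiser $\varpi_\lambda$. The Tate module is correspondingly a sum $\bigoplus L_\lambda^{p_\lambda}$ of Galois modules. By the elementary divisor theorem, the $\ell$-part of $\ker\varepsilon$ is a direct sum of Galois modules $L_\lambda/\varpi_\lambda^iL_\lambda$. One of these has exponent at least $\ell^m$. It has the quotient $L_\lambda/\ell^{m'}L_\lambda$, where $m'=m$ if $\ell$ is a uniformiser of $\mathcal D_\lambda$, and $m'=m-1$ otherwise. In the second case $\ell$ divides the discriminant, so $(\ell^{m-m'})$ is small.

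Lift the resulting map $T_{\mathfrak l}\to L_\lambda/\ell^{m'}L_\lambda$ to a $\Z_\ell$-linear map $\Phi:T_{\mathfrak l}\to L_\lambda$. It is equivariant modulo $\ell^{m'}$. The indices $b'_\ell=[L_\lambda:\im\Phi+\ell^{m'}L_\lambda]$ are small. The indices of the images of $G_K$ in the groups $\G(\Z_\ell)$ have product at most $c[K:\Q]$. So by Lemma~\ref{span}, the indices $b_\ell$ of their spans are small too. Put $e_\ell=\ell$ if $\ell$ ramifies in $E$, and $e_\ell=1$ otherwise.

Suppose that $\ell^{m'}>e_\ell b_\ell b'_\ell$. Then $\im\Phi$ has index $b'_\ell$ in $L_\lambda$. Moreover $\Phi$ is injective. Otherwise its kernel contains a primitive vector, and the span of the Galois orbit of that vector contains $e_\ell b_\ell T_{\mathfrak l}$. This gives $e_\ell b_\ell\Phi\equiv0\bmod\ell^{m'}$, which contradicts $b'_\ell L_\lambda\subset\im\Phi$. Taking determinants over $\Z_\ell$ in $\Phi\tau\equiv\tau\Phi$, we obtain
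\begin{equation}\label{det}
\det(\tau\mid T_{\mathfrak l})\equiv\det(\tau\mid L_\lambda)\pmod{\ell^{m'}/b'_\ell},\qquad\tau\in G_K.
\end{equation}
Let $n'$ be the product of the moduli in \eqref{det}, over the primes that satisfy our supposition. Then $n\le c^{\omega(n)+1}R^cn'$.

Apply \eqref{det} to the element $\tau$ that Lemma~\ref{hecke} attaches to $a\in\mathcal A$. The left side is $1$. The $p_\lambda$-th power of the right side is a bounded non-zero power of $a$. So there is a bounded $w>0$ with $a^w\equiv1\bmod n'$ for all $a\in\mathcal A$. It follows that
\[
2^{-\omega(n)}n'\le|(\Z/n')^\times|\le[K:\Q]\,(2w)^{\omega(n)}.
\]
Thus $n\le c^{\omega(n)+1}R^c$. Since $c^{\omega(n)}\ll n^{1/2}$, the proposition follows. \qed

\section{Finiteness}\label{sec:fin}

We prove Theorem~\ref{main} separately for surfaces that are and are not defined over $\Qb$. We then deduce Corollary~\ref{genus} and Theorem~\ref{primitive}.

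\subsection{Surfaces over $\Qb$}
Being special is invariant under $G_k$. Indeed, a Hodge substructure of $T_\Q\otimes V_C$ is the image of a Hodge projector, and this projector is absolutely Hodge \cite{DMOS}. Its conjugates cut out Hodge substructures with the same Hodge numbers.

Let $Y$ be a stratum. On a chart, $\beta$ is definable and has discrete fibres, so its fibres are finite. We may therefore partition $Y(\C)$ into finitely many definable sets $Y_j$, each contained in a chart, such that $\beta:Y_j\to\beta(Y_j)$ is a homeomorphism.

Let $y$ be a constant cycle curve with $\nu(y)$ of order $n$. By Proposition~\ref{orbits}, its conjugates give at least $c^{-1}n^{1/c}$ rational points of height at most $cn$ in one of the bounded sets $\beta(Y_j)$. The Pila--Wilkie theorem \cite{PW} states that a definable set has $O_\epsilon(N^\epsilon)$ rational points of height at most $N$ outside its connected semialgebraic subsets of positive dimension. So for large $n$ there is a conjugate $y'$ and an injective semialgebraic arc $\gamma:[0,1]\to\beta(Y_j)$ with $\gamma(0)=\beta(y')$.

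The arcs $\gamma$ and $\beta^{-1}\circ\gamma$ are continuous, and are real analytic on some interval $(0,\epsilon)$. Extend them holomorphically near a point of this interval. The extension of $\gamma$ lies in an algebraic curve, and the relation \eqref{betti} persists by analytic continuation. Proposition~\ref{AS} in setting (a) gives a non-zero $M$ that satisfies \eqref{closed} near that point. It then does so on $(0,\epsilon)$ by analyticity, and at $0$ by continuity. Hence $y'$ is special, and so is $y$.

Thus $n$ is bounded on the constant cycle curves that are not special. A bounded set contains finitely many rational points with bounded denominator, so there are finitely many such curves.

\subsection{Surfaces not defined over $\Qb$}\label{transc}
Spread out $S$ and a stratum $Y$ over a smooth $\Qb$-variety $\mathcal B$, so that they are the fibres over a $\Qb$-generic point $b\in\mathcal B(\C)$. The period map is non-constant by the Torelli theorem. Choose a smooth curve $B\subset\mathcal B_\C$ through $b$ on which the period map is non-constant, and with $\pi_1(B)\to\pi_1(\mathcal B_\C)$ surjective. This gives setting (b), with $\cY_b=Y$.

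Let $\Sigma\subset Y$ be the set of points at which the fibre of the Betti map of $\cY$ has positive dimension. It is definable. It contains every constant cycle curve $C$ in $Y$. Indeed, $C$ and a relation $n\kappa_C=0$ spread out to a multisection over $\mathcal B$ on which $\nu$ is torsion, and this multisection is \'etale over the generic point $b$.

The fibres of $\beta$ are complex analytic by \eqref{betti}. So by Proposition~\ref{AS} in setting (b), every point of $\Sigma$ at which $\beta$ is not rational is special. Decompose $\Sigma$ into finitely many analytic cells, each contained in a chart. On a cell of positive dimension, $\beta$ is rational at only countably many points, by Lemma~\ref{immersion}. By Baire's theorem, a single non-zero $M$ satisfies \eqref{closed} on an open subset of the cell, and hence on the whole cell. So the points of $\Sigma$ that are not special lie among the finitely many zero-dimensional cells. This completes the proof of Theorem~\ref{main}. \qed

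\subsection{The genus of a special curve}
Corollary~\ref{genus} follows from Theorem~\ref{main} and the next lemma. The argument is essentially that of van Geemen and Voisin \cite{vGV}. The bound $512$ also appears for isotrivial families of curves in \cite{CG}.

\begin{lemma}\label{spin}
Suppose that $E$ is totally real. Let $V$ be a polarisable rational Hodge structure of level one and weight $-1$, and let $M\subset T_\Q\otimes V$ be a non-zero Hodge substructure of level one. Then
\[
\dim V\ge[E:\Q]\cdot2^{\lfloor(m-1)/2\rfloor}.
\]
If $E=\Q$ and $m=21$, then $M$ and the image $V'$ of the contraction $T_\Q\otimes M\to V$ embed into powers of the Kuga--Satake Hodge structure of $T$.
\end{lemma}
\begin{proof}
Let $T_1\subset T_\C$ be the eigenspace of $E$ that contains $\sigma$. By \cite{Zar}, $\mathfrak s=\mathfrak{so}(T_1)$ is an ideal of the complex Mumford--Tate Lie algebra of $T\oplus V$. Write the Hodge cocharacter as $\mu_1+\mu'$, where $\mu_1\in\mathfrak s$ and $\mu'$ commutes with $\mathfrak s$. On the irreducible $\mathfrak s$-module of highest weight $(\lambda_1,\lambda_2,\dots)$, the extreme eigenvalues of $\mu_1$ are $\pm\lambda_1$. Hence a Hodge structure of level one contains only trivial modules and spin or half-spin modules. The latter have dimension $q=2^{\lfloor(m-1)/2\rfloor}\geq2$.

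Since $M$ is rational, its projection to $T_1\otimes V_\C$ is non-zero. If $\mathfrak s$ acted trivially on $V_\C$, then $M_\C$ would contain the module $T_1$, which we have excluded. So $V_\C$ contains a module of dimension $q$ for $\mathfrak s$, and likewise for each of its $[E:\Q]$ Galois conjugates. An irreducible module for the sum of these ideals on which $j$ of them act non-trivially has dimension at least $q^j\ge jq$. This proves the bound.

Now let $E=\Q$ and $m=21$. Then $\mathfrak s$ is rational, so its invariants are Hodge substructures. The same argument shows that neither $M$ nor $V'$ has a summand on which $\mathfrak s$ acts trivially. So both are sums of spin modules, and $\mu'$ acts on them by a scalar. The space of $\mathfrak s$-linear maps from either of them to the Kuga--Satake structure is therefore a rational Hodge structure of type $(0,0)$. This gives the embeddings.
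\end{proof}

\subsection{The primitive linear system}
We prove Theorem~\ref{primitive} for $(S,L)$ a $\Qb$-generic point of the moduli space in degree $2g-2$. By Corollary~\ref{genus} we may assume that $g\ge3$. Suppose that a stratum $Y\subset|L|$ contains infinitely many constant cycle curves. We first produce a family of curves on which $\sigma$ has a particular form, and then specialise it to an elliptic surface.

In the notation of Section~\ref{transc}, the set $\Sigma$ is infinite, so it has a point at which $\beta$ is not rational. Apply the proof of Proposition~\ref{AS} there. The monodromy of $T_\C$ is irreducible on $Y'$. A flat map $T_\C\to V_\C$ of pure Hodge type kills one of the three Hodge summands of $T_\C$, so it is zero. Thus $H_\Q^P=0$, and hence $M\ne0$.

Replace $S$ by the fibre over a very general point of $B$, which is again $\Qb$-generic. By \eqref{fixed} and \eqref{equal}, we obtain a family $Y''$ of curves in $|L|$ of positive dimension, on which $d\beta$ identifies each tangent space with $M_\C/F^0$. Contraction with $\sigma$ is a flat map $M_\C\to V_\C$ over $Y''$. It kills $F^0M_\C$, and it is injective on $M_\C/F^0$ by Lemma~\ref{immersion}. So $F^0M_\C$ is flat. After a finite cover, $M$ is therefore constant, and so is the image $V'$ of $T_\Q\otimes M\to V_\Q$.

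Let $A_1$ and $A_2$ be abelian varieties corresponding to $V'$ and $M$. Restrict the family to a curve in $Y''$, make a finite base change, and complete it to a smooth projective fibred surface $X\to Y_1$. We have a dominant map $f:X\to S$, a map $u:X\to A_1$ coming from the fixed part $V'$ of the Jacobians, and a map $z:Y_1\to A_2$ coming from the $M$-component of $\nu$. By Lemma~\ref{immersion}, $\phi(v)$ is the pullback of a form on $A_1$ that depends linearly on $dz(v)$. A $2$-form on $X$ is determined by these contractions. So
\begin{equation}\label{product}
f^*\sigma=\sum_iu^*\alpha_i\wedge z^*\alpha_i',\qquad\alpha_i\in H^0(\Omega^1_{A_1}),\quad\alpha_i'\in H^0(\Omega^1_{A_2}).
\end{equation}

Since $T_\Q$ is simple, $f^*T_\Q$ lies in the image of $H^1(A_1)\otimes H^1(A_2)(1)$. Spread out all of these data over a variety that dominates the moduli space. By semisimplicity, $f^*$ lifts to a morphism of variations $T_\Q\to H^1(A_1)\otimes H^1(A_2)(1)$, which gives \eqref{product} on every fibre. By Lemma~\ref{spin}, the $A_i$ are isogeny factors of powers of the Kuga--Satake family.

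Now specialise over a disc, as in \cite{BL}, to a non-isotrivial elliptic K3 surface $S_0$ whose Picard group is spanned by a section $s$ and a fibre $e$, with $L=s+ge$. Every member of $|L|$ on $S_0$ is the union of $s$ and fibres. After base change the $A_i$ extend to abelian schemes over the disc, since the Kuga--Satake family does. The morphism of variations also extends. Choose semistable models of $Y_1$ and $X$ on which $f$, $u$, $z$, $X\to Y_1$ and $Y_1\to|L|$ extend. Then \eqref{product} extends as an identity of relative $2$-forms on the smooth locus.

Some component $X_0$ of the central fibre dominates $S_0$, and on it both sides of \eqref{product} are non-zero. So $X_0$ maps onto a curve in the central fibre of the model of $Y_1$. The fibres of this map are sent into members of $|L|$. Hence their general components cover smooth elliptic fibres $E_t$ of $S_0$. Contract \eqref{product} with a tangent vector to the base. We find that the pullback of the holomorphic differential of $E_t$ comes from the central fibre of $A_1$. So a general $E_t$ is an isogeny factor of one fixed abelian variety. This contradicts non-isotriviality, and proves Theorem~\ref{primitive}. \qed

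\appendix
\section{Local heights at places of bad reduction}\label{app}

Here we prove Proposition~\ref{local} at an arbitrary finite place $v$. Fix a prime $\ell$ different from the residue characteristic, and an embedding $\Q_\ell\subset\C$. The pairings to be bounded are rational multiples of a fixed logarithm by (H1), so we may estimate them in $\C$.

\subsection{The pairing in terms of monodromy}
The cycles $Z_y,W_y$ determine a subquotient $\mathsf B_y$ of the geometric cohomology $H^3(X\setminus|Z_y|,|W_y|;\Q_\ell(2))$. Its graded pieces are
\[
\Q_\ell(1),\qquad\sH=H^2(S,\Q_\ell(1))\otimes H^1(\tC_y,\Q_\ell(1)),\qquad\Q_\ell.
\]
In a splitting of this filtration, the logarithm of the monodromy is a block matrix
\[
N=\begin{pmatrix}0&b&c\\0&N_\sH&a\\0&0&0\end{pmatrix}.
\]
The weight-monodromy conjecture holds for curves and surfaces \cite{RZ,dJ}, hence for $\sH$. As $\sH$ has weight $-1$, its first Galois cohomology over a finite extension of $k_v$ vanishes. So
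\begin{equation}\label{solv}
a\in\im N_\sH,\qquad b(\ker N_\sH)=0.
\end{equation}
With the appropriate sign convention, and with the valuation used to normalise $N$ in place of $-\log|\cdot|$, the local pairing is
\begin{equation}\label{mu}
\langle Z_y,W_y\rangle=c-b(N_\sH^{-1}a).
\end{equation}
See \cite[\S2]{Bei}, \cite{Scl} and \cite[\S8]{KNU}. The same formula applies over $\C((t))$ when \eqref{solv} holds. Having shrunk $Y$, we assume that the $\mathsf B_y$ form a lisse sheaf $\mathsf B$.

\subsection{A semistable model of the family}
Let $F$ be a sufficiently large finite extension of $k_v$, with value group $\Z$. By de Jong \cite{dJ}, we may replace $Y_F$ by an alteration with the following properties.
\begin{itemize}
\item It is the complement of a strict normal crossings divisor $\bigcup\mathcal Z_i$ in a regular projective $\mathcal O_F$-scheme $\overline{\cY}$. This divisor contains the closed fibre, and forms a strictly semistable pair with $\overline{\cY}$.
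\item The map to $|L|$ extends to $\overline{\cY}_F$, and $\cC$ extends to a semistable curve over $\overline{\cY}$.
\item The monodromy group of $\mathsf B$ is pro-$\ell$.
\end{itemize}
We call $i$ \emph{vertical} if $\mathcal Z_i$ lies in the closed fibre, and \emph{horizontal} otherwise.

Let $y\in Y(\bar F)$, and consider those $\mathcal Z_i$ that pass through its reduction. Let $x_i>0$ be the valuation at $y$ of a local equation of $\mathcal Z_i$. The vertical $x_i$ sum to $1$. By Abhyankar's lemma
\[
N=\sum_ix_iN_i,
\]
where the $N_i$ are the commuting logarithms of monodromy around the $\mathcal Z_i$. Up to simultaneous conjugation, they depend only on the connected stratum of $\bigcup\mathcal Z_i$ that contains the reduction \cite[\S1.7]{Del}. There are finitely many such strata, so we regard the $N_i$, with entries $a_i,b_i,c_i$, as fixed.

Let $N_S$ be the monodromy operator of $H^2(S)$. On $\sH$, the operator $N_i$ is $1\otimes n_i$ for horizontal $i$, and $N_S\otimes1+1\otimes n_i$ for vertical $i$. The $n_i$ are given by the Picard--Lefschetz formula. There is a splitting
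\[
H^1(\tC)=U\oplus U_{\mathrm{ab}}\oplus U^*,
\]
where $U$ is the first homology of the dual graph, in which $n_i$ is a rational positive semidefinite form $q_i:U\to U^*$, extended by zero. The form $q=\sum x_iq_i$ is positive definite.

\begin{lemma}\label{horizontal}
There is a splitting in which, for every horizontal $i$, we have $a_i=0$, $b_i=0$, and $c_i$ is the multiplicity of the pullback of $\Xi$ along $\mathcal Z_i$.
\end{lemma}
\begin{proof}
The horizontal $N_i$ are the local monodromies at a point $y_0$ of the generic fibre of $\overline{\cY}$, so we may work over $\C$. Over a small polydisc $\Delta$ around $y_0$, all curves lie in a neighbourhood $U_0\subset S$ that deformation retracts onto the support of $C_{y_0}$. As in Section~\ref{arch}, $T_\Q$ restricts to zero on $U_0$. So $[\Pi]$ vanishes on $S\times U_0$. The classes of the families of cycles $Z$ and $W$ therefore vanish in $H^4(S\times\cC|_{\Delta\cap Y},\Q)$. Their Leray components in $H^1(\Delta\cap Y,\sH)$ are the classes of the two extensions given by $(a_i)$ and $(b_i)$. So both extensions split.

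In the resulting splitting, \eqref{mu} shows that $c_i$ is the local pairing over a disc transverse to $\mathcal Z_i$ at a general point. Over this disc $S$ is constant, and every curve in it is orthogonal to $T$. The argument of Section~\ref{good} identifies $c_i$ with the multiplicity of $\Xi$.
\end{proof}

\subsection{The estimate}
Two local Weil functions for the same divisor on $\overline{\cY}_F$ differ by a bounded function. So Lemma~\ref{horizontal} gives
\[
c=\sum_ix_ic_i=\lambda_w(y)+O(1).
\]
It remains to bound $b(N_\sH^{-1}a)$. The vectors $a=\sum x_ia_i$ and $b=\sum x_ib_i$ involve only vertical indices, so they are bounded. For horizontal $i$ and vertical $j$, the relation $[N_i,N_j]=0$ gives $(1\otimes n_i)a_j=0$. Hence
\begin{equation}\label{qa}
(1\otimes q)a\ \text{ is bounded.}
\end{equation}

Decompose $H^2(S)$ into Jordan blocks $Q$ for $N_S$. Each $N_i$ preserves the summands $Q\otimes U_{\mathrm{ab}}$ and $Q\otimes(U\oplus U^*)$ of $\sH$, so we treat them separately. On $Q\otimes U_{\mathrm{ab}}$ the operator $N_\sH=N_S\otimes1$ does not depend on $y$, so the contribution is bounded.

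Suppose that $\dim Q\ge2$. Fix an endomorphism $\rho$ of $Q$ with $N_S\rho=1$ on $\im N_S$. Let $(a',a'')$ be the component of $a$ in $Q\otimes(U\oplus U^*)$. We must solve
\[
N_S\alpha'=a',\qquad N_S\alpha''+q\alpha'=a''.
\]
A solution exists by \eqref{solv}. As $\ker N_S\subset\im N_S$ on $Q$, it follows that
\[
\alpha'=\rho a',\qquad\alpha''=\rho(a''-\rho\,qa')
\]
is also a solution. It is bounded by \eqref{qa}, and so is the value of $b$ on it.

Finally suppose that $\dim Q=1$, so that $N_\sH$ is $q:U\to U^*$. For vertical $i$, apply \eqref{solv} to a point of $Y$ whose reduction lies on $\mathcal Z_i$ alone. Its monodromy is conjugate to $N_i$. So the components of $a_i$ and $b_i$ in this summand are $q_i\alpha_i$ and $q_i\beta_i$, for fixed $\alpha_i,\beta_i\in U_\C$. The contribution is
\[
q^{-1}\Big(\sum x_iq_i\beta_i,\ \sum x_iq_i\alpha_i\Big),
\]
with sums over vertical $i$. For any $u\in U_\C$, the Cauchy--Schwarz inequality gives
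\[
\Big|\sum x_iq_i(\alpha_i,u)\Big|^2\le\Big(\sum x_iq_i(\alpha_i,\bar\alpha_i)\Big)\,q(u,\bar u).
\]
Thus $\sum x_iq_i\alpha_i$ is bounded in the Hermitian norm defined by $q^{-1}$, and the same holds with $\beta_i$ in place of $\alpha_i$. So this contribution is bounded too. This completes the proof of Proposition~\ref{local}. \qed

\end{document}
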